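\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\col}{3-\textsc{Coloring}}
\newcommand{\lcol}{\textsc{List} 3-\textsc{Coloring}}
\newcommand{\Solve}{\textnormal{\textsc{Solve}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Simpler and faster 3-coloring of diameter-2 graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We revisit the \lcol{} problem in graphs of diameter 2. In 2021, D\k{e}bski, Piecyk, and Rz\k{a}\.zewski solved it in time $2^{\Oh(n^{1/3}\log^2 n)}$ on $n$-vertex graphs, using four branching rules and a probabilistic lemma.

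We give a short proof of their theorem, with one branching rule and two elementary counting arguments. The proof yields the stronger bound $2^{\Oh(\log^3 n)}$, so the problem can be solved in quasipolynomial time. The key fact is that in a diameter-2 graph, every set of more than $\log_2 n+1$ vertices has a coloring that is refuted just by propagating forced colors.
\end{abstract}

\section{Introduction}

Bounding the diameter of the input graph seldom makes a hard problem easier, since one universal vertex brings the diameter of any graph down to at most 2. For example, this construction reduces \col{} in general graphs to 4-\textsc{Coloring} in diameter-2 graphs. It gives no hardness for three colors, and the complexity of \col{} in diameter-2 graphs is a long-standing question. The known algorithms also handle \lcol{}. There the input is a graph $G$ with a set $L(v)\subseteq\{1,2,3\}$ for each vertex $v$, and a \emph{solution} is a proper coloring $\phi$ of $G$ with $\phi(v)\in L(v)$ for all $v$.

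The first subexponential algorithm is due to Mertzios and Spirakis~\cite{MS}. It tries all colorings of a dominating set of size $\Oh(\sqrt{n\log n})$. Each of them leaves at most two colors per vertex, and such an instance reduces to 2-\textsc{Sat}. The exponent was later lowered as follows.

\begin{theorem}[D\k{e}bski, Piecyk, Rz\k{a}\.zewski~\cite{DPR}]\label{thm:dpr}
There is an algorithm for \lcol{} in $n$-vertex diameter-2 graphs with running time $2^{\Oh(n^{1/3}\log^2 n)}$.
\end{theorem}

Their proof measures progress by the number of vertices that still have three available colors. Three branching rules make the graph induced by these vertices sparse and nearly of diameter 2. Two rounds of random sampling, analyzed with Chernoff bounds, then show that correctly coloring some $\Oh(n^{1/3}\log n)$ vertices decreases the measure by a constant factor. A fourth rule searches for these vertices.

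We know of no later improvement or simplification of Theorem~\ref{thm:dpr}. Polynomial-time algorithms exist when certain short cycles are also forbidden~\cite{MPS,Mur}. Groenland, Koerts, and Spirkl~\cite{GKS} extended the sampling method to diameter 3, and asked whether diameter 2 admits a quasipolynomial-time algorithm~\cite[Problem~1]{GKS}.

\paragraph{Our results.}
We give a simple proof of the following statement, which implies Theorem~\ref{thm:dpr} and answers this question.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm for \lcol{} in $n$-vertex graphs of diameter at most 2 with running time $2^{\Oh(\log^3 n)}$.
\end{theorem}

In particular, the problem is not $\mathsf{NP}$-hard unless every problem in $\mathsf{NP}$ can be solved in quasipolynomial time.

Let us outline the proof, which is given in Section~\ref{sec:main}. Call a set of vertices \emph{flexible} if, however we color it, propagating forced colors produces no conflict. In a diameter-2 graph, each new element of a flexible set doubles the number of vertices that its colorings can tell apart. So flexible sets have logarithmic size, and we can afford to count them. Their number is our measure of progress. Every vertex $v$ has a color $c_v$ whose assignment to $v$ destroys at least a third of the flexible sets. A solution that avoids $c_v$ at every vertex $v$ is found by 2-\textsc{Sat}. For any other solution, we guess a vertex $v$ colored $c_v$ and recurse.

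The measure is borrowed from the theory of VC dimension, with flexible sets in the role of shattered sets. The count in Lemma~\ref{lem:drop} is a three-valued form of the one behind Pajor's version of the Sauer--Shelah lemma~\cite{Pajor}. Alon, Hanneke, Holzman, and Moran~\cite{AHHM} used the number of shattered sets as a potential that drops by a constant factor after each wrong prediction, and obtained covers of quasipolynomial size in this way. For covering results over larger alphabets, see Gao, Ma, Rong, and Tran~\cite{GMRT} and Moran, Sharon, Tsubari, and Yosebashvili~\cite{MSTY}. Forcing the colors of common neighbors and finishing with 2-\textsc{Sat} are both used in~\cite{DPR}. What we believe to be new is the logarithmic bound (Lemma~\ref{lem:small}), together with defining the measure through propagation, which makes it computable.

Section~\ref{sec:ext} discusses what else the argument gives.

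\section{Preliminaries}

Throughout, $G=(V,E)$ is a graph with $n\geq 2$ vertices, $[3]:=\{1,2,3\}$, and logarithms are binary. The graph has diameter at most 2 if any two distinct nonadjacent vertices have a common neighbor. A \emph{coloring} of a set $S\subseteq V$ is any function $\sigma\colon S\to[3]$, not necessarily proper.

The only external result that we need is the standard reduction to 2-\textsc{Sat}.

\begin{theorem}[Edwards~\cite{Edwards}]\label{thm:edwards}
Instances of \lcol{} in which every list has at most two elements can be decided in polynomial time.
\end{theorem}

\paragraph{Propagation rule.}
A \emph{precoloring} is any set $P\subseteq V\times[3]$. We identify a coloring $\sigma$ of $S$ with the precoloring $\{(v,\sigma(v)) : v\in S\}$, and write $P+(v,c)$ for $P\cup\{(v,c)\}$. Let $\overline{P}$ be the smallest superset of $P$ that is closed under the following rule.
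\begin{enumerate}
\item[(R)] If the set contains $(x,a)$ and $(y,b)$, where $\{a,b,c\}=[3]$, then add $(z,c)$ for every common neighbor $z$ of $x$ and $y$.
\end{enumerate}
We say that $P$ \emph{forces} $v$ to $c$ if $(v,c)\in\overline{P}$. It is \emph{consistent} if it forces no vertex to two different colors and no two adjacent vertices to the same color. This can be tested in polynomial time, since at most $3n$ pairs are ever added. These definitions ignore the lists, so they are invariant under permuting the colors.

\begin{observation}\label{obs:basic}
If $P\subseteq Q$, then $\overline{P}\subseteq\overline{Q}$; in particular, subsets of consistent precolorings are consistent. Every proper 3-coloring of $G$ is consistent.
\end{observation}
\begin{proof}
The set $\overline{Q}$ contains $P$ and is closed under (R), so it contains $\overline{P}$. A proper 3-coloring $\phi$ of $G$ is closed under (R), so $\overline{\phi}=\phi$.
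\end{proof}

\paragraph{Flexible sets.}
A set $S\subseteq V$ is \emph{$P$-flexible} if $P\cup\sigma$ is consistent for every coloring $\sigma$ of $S$. When $P=\emptyset$, we just say \emph{flexible}. Define
\[
\mu(P):=\text{the number of $P$-flexible subsets of $V$}.
\]
By Observation~\ref{obs:basic}, every $P$-flexible set is flexible, and so are all its subsets. If $P$ is consistent, then the empty set is $P$-flexible, and thus $\mu(P)\geq 1$.

\section{Coloring diameter-2 graphs in quasipolynomial time}\label{sec:main}

Our first lemma is the only place where the diameter is used.

\begin{lemma}\label{lem:small}
If $G$ has diameter at most 2, then every flexible set has at most $\log n+1$ elements.
\end{lemma}

\begin{proof}
Say that $S$ \emph{separates} vertices $x$ and $y$ if some coloring of $S$ forces $x$ to $a$ and $y$ to $b$, for some colors $a\neq b$. A flexible set never separates a vertex from itself. We show by induction that for every flexible set $S$ with $|S|\geq2$ there is a set of $2^{|S|-1}$ vertices, every two of which are separated by $S$. This gives $2^{|S|-1}\leq n$, as required.

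If $|S|=2$, we take $S$ itself. Otherwise, pick $s\in S$ and let $X$ be the set of $2^{|S|-2}\geq2$ vertices obtained for $S\setminus\{s\}$. For distinct $x,y\in X$, by permuting colors we get a coloring $\sigma_{xy}$ of $S\setminus\{s\}$ that forces $x$ to 1 and $y$ to 2. As $S$ is flexible, all three extensions of $\sigma_{xy}$ to $s$ are consistent. Coloring $s$ with 2 shows that $x\neq s$, and coloring $s$ with 1 shows that $x$ is not adjacent to $s$. Hence for every $x\in X$ we can fix a common neighbor $x'$ of $x$ and $s$.

Now for all distinct $x,y\in X$, rule (R) gives the following forced colors:
\[
\begin{array}{c|cccc}
 & x & y & x' & y'\\ \hline
\sigma_{xy}+(s,3) & 1 & 2 & 2 & 1\\
\sigma_{xy}+(s,2) & 1 & 2 & 3 &
\end{array}
\]
By the first row, $S$ separates $x$ from $y$ and $x'$ from $y'$. By the second row, it separates $x'$ from both $x$ and $y$. Thus the vertices $x$ and $x'$, over all $x\in X$, are pairwise separated by $S$. In particular they are pairwise distinct, so there are $2|X|=2^{|S|-1}$ of them.
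\end{proof}

The second lemma tells us which colors to branch on.

\begin{lemma}\label{lem:drop}
For every precoloring $P$ and every vertex $v$, there is a color $c$ such that $\mu(P+(v,c))\leq\frac23\,\mu(P)$.
\end{lemma}

\begin{proof}
Let $\cF$ be the family of $P$-flexible sets, and for $c\in[3]$ let $\cF_c$ be the family of $(P+(v,c))$-flexible sets. Observation~\ref{obs:basic} gives $\cF_c\subseteq\cF$. No set in $\cF_c$ contains $v$, since a coloring of that set could give $v$ a color other than $c$.

If $S$ belongs to all of $\cF_1,\cF_2,\cF_3$, then $P\cup\sigma+(v,c)$ is consistent for every coloring $\sigma$ of $S$ and every color $c$. So $S\cup\{v\}$ belongs to $\cF$, but to none of $\cF_1,\cF_2,\cF_3$. The map $S\mapsto S\cup\{v\}$ is injective on sets avoiding $v$. Hence at least as many members of $\cF$ lie in none of the three families as in all three, and on average a member of $\cF$ lies in at most two. That is,
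\[
|\cF_1|+|\cF_2|+|\cF_3|\leq 2|\cF|,
\]
and we choose $c$ for which $|\cF_c|$ is smallest.
\end{proof}

It remains to put the two lemmas together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(G,L)$ be the input; it stays fixed during the recursion. We call $\Solve(\emptyset)$, where $\Solve(P)$ is the following procedure.
\begin{enumerate}
\item If $P$ is not consistent, return \textsc{no}.
\item For every $v\in V$, find a color $c_v$ with $\mu(P+(v,c_v))\leq\frac23\,\mu(P)$. It exists by Lemma~\ref{lem:drop}.
\item Using Theorem~\ref{thm:edwards}, test whether $G$ has a proper coloring from the lists $L(v)\setminus\{c_v\}$. If so, return \textsc{yes}.
\item Call $\Solve(P+(v,c_v))$ for every $v\in V$. Return \textsc{yes} if one of these calls does, and \textsc{no} otherwise.
\end{enumerate}

\emph{Correctness.} An answer \textsc{yes} always originates in step 3, which certifies that $(G,L)$ has a solution. Conversely, let $\phi$ be a solution. We show by induction on $\mu(P)$ that $\Solve(P)$ returns \textsc{yes} whenever $P\subseteq\phi$. By Observation~\ref{obs:basic}, such a $P$ is consistent, so it passes step 1 and $\mu(P)\geq1$. If $\phi(v)\neq c_v$ for all $v$, then step 3 succeeds. Otherwise $P+(v,c_v)\subseteq\phi$ for some $v$. This precoloring has smaller measure than $P$, so the corresponding call in step 4 returns \textsc{yes}.

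\emph{Running time.} Let $k:=\lfloor\log n\rfloor+1$. By Lemma~\ref{lem:small}, every $P$-flexible set has at most $k$ elements, so $\mu(P)\leq(n+1)^k$. We compute $\mu(P)$ by testing all colorings of all sets of size at most $k$, in time $3^k(n+1)^k\cdot n^{\Oh(1)}$. Thus steps 1--3 take time $2^{\Oh(\log^2 n)}$.

A call at depth $d$ that passes step 1 satisfies
\[
1\leq\mu(P)\leq(2/3)^d\,(n+1)^k,
\]
so the recursion has depth $\Oh(k\log n)=\Oh(\log^2 n)$. Each call makes at most $n$ further calls. The total time is therefore $n^{\Oh(\log^2 n)}\cdot2^{\Oh(\log^2 n)}=2^{\Oh(\log^3 n)}$.
\end{proof}

\section{Possible extensions}\label{sec:ext}

\paragraph{Covering all colorings.}
The colors $c_v$ do not depend on $L$. Suppose that step 3 only outputs the lists $[3]\setminus\{c_v\}$ and always continues to step 4. For a diameter-2 graph $G$, we then obtain $2^{\Oh(\log^3 n)}$ assignments of two-element lists. By the same induction as above, every proper 3-coloring of $G$ obeys one of them. So the weighted problems raised in~\cite{DPR} reduce in quasipolynomial time to the case of lists of size at most two. This does not solve them, as Theorem~\ref{thm:edwards} does not handle weights.

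\paragraph{Other classes and better bounds.}
The algorithm works in any graph for which we know an upper bound $k\geq1$ on the size of flexible sets, and then takes time $2^{\Oh(k\log^2 n)}$. It would be interesting to find other natural classes in which $k$ is small. For diameter 2, the existence of a polynomial-time algorithm remains open.

\end{document}
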